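\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{Almost Universally-Optimal and Message-Optimal\\ Deterministic Distributed Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The shortcut quality $\SQ(G)$ of a network $G$ is a universal lower bound: MST and many other global problems need $\tilde\Omega(\SQ(G))$ rounds on $G$, even for an algorithm designed for $G$ alone. When the topology is unknown, the best published algorithm parameterized by $\SQ(G)$ is randomized and takes $\poly(\SQ(G))\cdot n^{o(1)}$ rounds. This leaves two questions:
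\begin{itemize}
\item Can an algorithm be as fast as possible on every network while sending little more than one message per edge?
\item Can it do so without randomness?
\end{itemize}
We answer both affirmatively, up to subpolynomial factors. We give a \emph{deterministic} CONGEST algorithm for MST, sub-graph connectivity and part-wise aggregation that, on every unknown network with $n$ nodes and $m$ edges, takes $\SQ(G)\cdot n^{o(1)}$ rounds and sends $m^{1+o(1)}$ messages. The same bounds hold in asynchronous networks. They also carry over to the known randomized algorithms for exact min-cut and $(1+\eps)$-approximate shortest paths.

The main tool is a deterministic, message-efficient construction of a virtual network. It embeds in $G$ with subpolynomial congestion, and it replaces all flows over paths of a given length by flows over paths of $n^{o(1)}$ hops.
\end{abstract}

\tableofcontents

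\section{Introduction}

A message-passing algorithm has two basic costs: the number of rounds it takes and the number of messages it sends. For the minimum spanning tree (MST) problem, both are understood in the worst case. On a network with $n$ nodes, $m$ edges and diameter $D$, one may need $\tilde\Omega(D+\sqrt n)$ rounds~\cite{PR00,DHK12} and $\Omega(m)$ messages~\cite{AGPV90,KPPRT15}.\footnote{The symbols $\tilde O,\tilde\Omega,\tilde\Theta$ hide powers of $\log n$. Logarithms are to base two. Message bounds refer to the standard $KT_0$ model, where a node does not initially know the IDs of its neighbors.} For a long time each bound could be matched only at the expense of the other. Pandurangan, Robinson and Scquizzato~\cite{PRS17} matched both at once, and Elkin~\cite{Elk20} did so deterministically.

The $\sqrt n$ term comes from special networks, and many others allow much faster algorithms. Garay, Kutten and Peleg~\cite{GKP98} therefore asked for \emph{universally-optimal} algorithms, which compete on each network with the best algorithm for that network. Haeupler, Wajc and Zuzic~\cite{HWZ21} identified the benchmark. They proved that the shortcut quality $\SQ(G)$ lower bounds the time for MST and related problems on every $G$, and they matched this bound when the topology is known in advance.

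\subsection{The Price of Adapting to the Network}

An algorithm that does not know the topology has to discover good routes before it can use them. Haeupler, R\"acke and Ghaffari~\cite{HRG22} did this in $\poly(\SQ(G))\cdot n^{o(1)}$ rounds with a randomized algorithm.

Such a search is expensive in messages as well as in time. The known distributed methods for finding many paths of $h$ hops run for $\poly(h)$ rounds and may use every edge in every round. Here $h$ is about $\SQ(G)$. Even a search that took only $h$ rounds could send $mh$ messages, which is $mn^{\Omega(1)}$ on many networks. Whether universally-optimal time is compatible with optimal message complexity is one of the open questions of~\cite{HWZ21}. For deterministic algorithms on unknown networks, the $\tilde O(D+\sqrt n)$ bound had been improved only on special graph classes.

\subsection{Our Results}

We show that adapting to the network costs only a subpolynomial factor in both measures, and needs neither randomness nor a common clock. Throughout, $\eta$ is a parameter with
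\[
\eta^{O(1)}=2^{O(\log^{3/4}n\,(\log\log n)^{1/4})}=n^{o(1)}.
\]

\begin{framed}
\begin{theorem}\label{thm:main}
There are deterministic CONGEST algorithms for MST, spanning connected subgraph verification and part-wise aggregation that need no knowledge of the topology and, on every network $G$, use
\[
\SQ(G)\cdot\eta^{O(1)}\text{ rounds}\qquad\text{and}\qquad m\cdot\eta^{O(1)}\text{ messages}.
\]
The same bounds hold in asynchronous networks.
\end{theorem}
\end{framed}

Up to the factor $\eta^{O(1)}$, the time is optimal on \emph{every} network, even against randomized algorithms that know the network~\cite{HWZ21}. Up to the same factor, the message bound matches the worst-case bound $\Omega(m)$. Our overhead is not polylogarithmic, so universal optimality in the strict $\tilde O(1)$ sense of~\cite{HWZ21} remains open for unknown topologies.

The underlying primitives adapt to the instance at hand, and not only to the network. Below, $Q(\calP)$ and $Q(S)$ denote the best shortcut quality for the given parts $\calP$ and the given pairs $S$ (see Section~\ref{sec:shortcuts}).

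\begin{theorem}\label{thm:instance}
The following can be done deterministically on an unknown network.
\begin{enumerate}[(a)]
\item For a set $S$ of $k\le n^2$ labeled pairs, deliver one message within each pair, using $(Q(S)+D)\eta^{O(1)}$ rounds and $(m+kQ(S))\eta^{O(1)}$ messages.
\item For labeled parts $\calP$, solve part-wise aggregation and construct a shortcut of quality $(Q(\calP)+D)\eta^{O(1)}$, using $(Q(\calP)+D)\eta^{O(1)}$ rounds and $m\eta^{O(1)}$ messages.
\end{enumerate}
\end{theorem}

In (a), even protocols that know $G$ and $S$ and use network coding need $\tilde\Omega(Q(S))$ rounds~\cite{HWZ20,HWZ21}. Part-wise aggregation is also the only global operation of the Minor-Aggregation model~\cite{ZGYHS22,GZ22}, which gives further applications.

\begin{corollary}\label{cor:minor}
One Minor-Aggregation round can be simulated deterministically with $\SQ(G)\eta^{O(1)}$ rounds and $m\eta^{O(1)}$ messages. Hence exact weighted min-cut and, for constant $\eps>0$, undirected $(1+\eps)$-approximate single-source shortest paths have randomized algorithms with $\SQ(G)n^{o(1)}$ rounds and $m^{1+o(1)}$ messages.
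\end{corollary}

\subsection{Related Work}

\paragraph{Time and messages together.} The algorithm of Gallager, Humblet and Spira~\cite{GHS83} is message-efficient, and that of Kutten and Peleg~\cite{KP98} is time-efficient. After~\cite{PRS17,Elk20} combined the two guarantees, Haeupler, Hershkowitz and Wajc~\cite{HHW18} extended the combination to tree-restricted shortcuts. Elkin and Goldenfeld~\cite{EG26} added small memory, and the asynchronous case was treated in~\cite{DKMPP22,GT23}. On general graphs, all these algorithms have the $D+\sqrt n$ guarantee. Like them, we let only one representative of each large fragment communicate over long distances.

\paragraph{Deterministic algorithms beyond the worst case.} Shortcuts were introduced by Ghaffari and Haeupler~\cite{GH16}. Deterministic algorithms that beat $\sqrt n$ are known for graphs without dense minors~\cite{GH21}, for expanders~\cite{CS20}, and for known topologies~\cite{HPRSZ24}. We use the expander decomposition and routing of Chang and Saranurak~\cite{CS20} as black boxes.

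\paragraph{Length-constrained flows.} Our plan of stacking flow shortcuts of growing length is taken from the sequential and parallel low-step flow emulators of Haeupler, Hershkowitz, Li, Roeyskoe and Saranurak~\cite{HHLRS24}. These rest on length-constrained expander decompositions~\cite{HRG22}. We replace those decompositions by a partition that can be computed deterministically in CONGEST, and we use the low congestion of the stack to bound messages.

Several other ideas are borrowed. The entropy potential of Section~\ref{sec:cluster} is due to Khandekar, Khot, Orecchia and Vishnoi~\cite{KKOV07}. Linking a cut to the clusters by a second flow follows R\"acke, Shah and T\"aubig~\cite{RST14}. Our flow routine combines exponential edge lengths~\cite{AAP93} with blocking flows. Its path counting and rounding follow Cohen~\cite{Coh95} and Haeupler, Hershkowitz and Saranurak~\cite{HHS23}, who gave deterministic CONGEST algorithms for length-constrained flows. We include a short version with the charging property that we need.

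\subsection{Paper Outline}
Section~\ref{sec:prelims} gives definitions and background, and Section~\ref{sec:overview} states the two main technical theorems. Sections~\ref{sec:flow} and~\ref{sec:cluster} develop the flow and clustering routines. Section~\ref{sec:lowhop} builds the virtual network, and Section~\ref{sec:match} derives our results from it. Section~\ref{sec:conclusion} lists open questions. Blocking flows and asynchrony are deferred to the appendices.

\section{Preliminaries}\label{sec:prelims}

\subsection{Models and Problems}

\paragraph{CONGEST.} The network is a connected graph $G=(V,E)$. A node initially knows its unique $O(\log n)$-bit ID, its ports and its input. In a round it may send one $O(\log n)$-bit message over each incident edge.

We always begin by electing a leader and building a BFS tree. This takes $O(D\log n)$ rounds and $O(m\log n)$ messages deterministically~\cite{KPPRT15}. Afterwards a \emph{global sum}, which computes and announces a sum or maximum over all nodes, takes $O(D)$ rounds and $O(n)$ messages. In particular $n$ is known, and we assume that it exceeds a large constant.

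\paragraph{Problems.} In MST, edges have $O(\log n)$-bit weights, and each node must learn the weight of the tree and its incident tree edges. In spanning connected subgraph verification, all nodes must learn whether a set of marked edges connects $V$.

\paragraph{Parameters.} Let $\lambda=\lceil 2^{\sqrt{\log n\log\log n}}\rceil$ and $\eta=\lceil 2^{\sqrt{\log n\log\lambda}}\rceil$. Then $\log n\le\lambda\le\eta$, and
\begin{equation}\label{eq:param}
(\log n)^{\log n/\log\lambda}\le\lambda,\qquad \lambda^{\log n/\log\eta}\le\eta .
\end{equation}
All auxiliary multigraphs have size $n^{O(1)}$, and their vertices and edges have $O(\log n)$-bit IDs. All capacities and hop bounds given to our routines are integers of size $n^{O(1)}$. The constants in exponents are absolute.

\subsection{The Low-Congestion Shortcut Framework}\label{sec:shortcuts}

\emph{Parts} are disjoint sets $\calP=(P_1,P_2,\dots)$ of nodes, each inducing a connected subgraph. In \emph{part-wise aggregation}, every node has an $O(\log n)$-bit value and must learn the aggregate of the values in its part under a commutative and associative operation. The parts are \emph{labeled} if every node knows a unique label of its part. Otherwise they are given as the components of a set of marked edges.

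\begin{definition}[\cite{GH16}]
A shortcut for $\calP$ assigns an edge set $H_i\subseteq E$ to each $P_i$. It has quality $c+d$ if every edge lies in at most $c$ sets $H_i$, and any two nodes of $P_i$ are within distance $d$ in $G[P_i]\cup H_i$. Let $Q(\calP)$ be the best quality for $\calP$, and let $\SQ(G)=\max_{\calP}Q(\calP)$.
\end{definition}

The single part $V$ shows that $D\le\SQ(G)$. For a set $S$ of pairs of distinct nodes, $Q(S)$ is the least $q$ such that the pairs can be joined by paths of at most $q$ edges, with at most $q$ paths on any edge. Pairs are \emph{labeled} if both endpoints of each pair know a unique label of that pair.

\subsection{Flows, Moving Cuts and Embeddings}

A \emph{flow} gives nonnegative real weights to simple paths. Its \emph{demand} records the total weight between each pair of endpoints. Its \emph{dilation} is the largest number of edges on a path of positive weight, and its \emph{congestion} is the largest total weight on an edge. We may describe flows by walks, since shortening a walk to a path increases neither quantity.

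As in~\cite{HWZ20,HWZ21}, a \emph{moving cut} is an assignment of integer lengths $\ell(e)\ge1$. With edge capacities $c(e)$, its \emph{capacity} is $\capa(\ell)=\sum_e c(e)(\ell(e)-1)$. A \emph{token} at a vertex $v$ is a new leaf, simulated by $v$ and attached to $v$ by an edge of capacity one.

\begin{definition}
A multigraph $H'$ is \emph{$(d,c)$-embedded} in $H$ if its vertices are hosted by vertices of $H$, each of its edges is realized by a walk of at most $d$ edges of $H$ between the hosts, and each edge of $H$ is traversed at most $c$ times in total. The traversals of an edge have distinct \emph{lane} numbers in $\{1,\dots,c\}$, and every vertex of $H$ knows how the lanes are joined at it.
\end{definition}

Embeddings compose without communication, by using pairs of lane numbers. A $(d',c')$-embedding into a $(d,c)$-embedded graph is thus a $(dd',cc')$-embedding. An \emph{$H$-round} is one round of CONGEST on $H$.

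\begin{lemma}[Transfers]\label{lem:transfer}
Let $H'$ be $(d,c)$-embedded in $H$. Sending $M$ messages over the edges of $H'$, at most $b$ per edge and direction, takes $O(c(d+b))$ $H$-rounds and at most $\min\{dM,\,2bc|E(H)|\}$ messages of $H$.
\end{lemma}
\begin{proof}
Each edge of $H$ cycles through its $c$ lanes. In each cycle, every lane forwards its oldest waiting message in each direction. By induction, the $j$-th message on a walk crosses the $i$-th edge by cycle $i+j-1$. Each message crosses at most $d$ edges, and each lane carries at most $2b$ messages.
\end{proof}

\subsection{Expanders}

A graph has \emph{conductance} at least $\phi$ if the number of edges leaving any vertex set is at least $\phi$ times the smaller of the degree sums of the set and its complement.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{CS20}}]\label{thm:cs}
On graphs with $n^{O(1)}$ vertices there are deterministic CONGEST algorithms for the following tasks.
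\begin{enumerate}[(a)]
\item Given $\eps\in(0,1)$, find vertex-disjoint subgraphs of conductance at least $(\eps/\lambda)^{O(1)}$ that contain all but an $\eps$ fraction of the edges. This takes $(\lambda/\eps)^{O(1)}$ rounds.
\item In a graph of conductance at least $\phi$, where each vertex is the source and destination of $O(1)$ addressed messages, forward all messages to their destinations. This takes $\poly(1/\phi)\,2^{O(\log^{2/3}n\log^{1/3}\log n)}\le(\eta/\phi)^{O(1)}$ rounds.
\end{enumerate}
\end{theorem}

\begin{lemma}[Standard]\label{lem:expflow}
In a graph with $n^{O(1)}$ vertices and conductance at least $\phi$, any demand in which each vertex is an endpoint of at most $\gamma$ units can be routed with dilation $O(\phi^{-2}\log n)$ and congestion $O(\gamma\phi^{-2}\log n)$.
\end{lemma}
\begin{proof}
After $t=O(\phi^{-2}\log n)$ steps, the lazy random walk from any vertex dominates half of the stationary distribution pointwise~\cite{SJ89}. For each unit of demand, start walks of total weight two at each endpoint. From each side keep weight one that ends in the stationary distribution, and join the two sides. The weight at a vertex $v$ is initially at most $2\gamma\deg(v)$, and the walk preserves this bound. So each step puts weight $O(\gamma)$ on each edge.
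\end{proof}

\section{Technical Overview}\label{sec:overview}

Let $q\approx\SQ(G)$. After local merging, at most $n/q$ representatives need to communicate over long distances, and suitable paths of congestion and dilation $O(q)$ exist between them. Using these paths costs only $O(n)$ messages. The difficulty is to find them.

\subsection{Making every route short}

We never search for paths with more than $n^{o(1)}$ hops. Instead we first change the network.

\begin{framed}
\begin{theorem}[Low-hop networks]\label{thm:lowhop}
Given $1\le q\le n^3$, one can deterministically construct a multigraph $G^*$ on $V$ that is $(q\eta^{O(1)},\eta^{O(1)})$-embedded in $G$, using $(q+D)\eta^{O(1)}$ rounds and $m\eta^{O(1)}$ messages. The demand of every flow in $G$ with dilation $q$ and congestion $\gamma$ can be routed in $G^*$ with dilation $\lambda^{O(1)}$ and congestion $\gamma\eta^{O(1)}$.
\end{theorem}
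\end{framed}

A round of $G^*$ lasts $q\eta^{O(1)}$ real rounds. It costs only $m\eta^{O(1)}$ messages, however, because the embedding has low congestion. So we can afford any algorithm on $G^*$ whose round complexity is polynomial in its hop bound. The same accounting pays for the construction, which shortens routes by a factor $\eta$ at a time and runs each step on the network produced by the previous one.

\subsection{Letting partners meet}

Two partners do not know where to find each other, so we use a partition that works for all pairings at once.

\begin{framed}
\begin{theorem}[Meeting]\label{thm:meet}
Given $1\le q\le n^3$ and $k\le n^3$ tokens in $G$, one can deterministically partition the tokens into pieces with the following properties.
\begin{enumerate}[(i)]
\item Take any disjoint pairs of tokens whose hosts can be joined by paths of congestion and dilation at most $q$. At most $k/10$ of these pairs are split between two pieces.
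\item The pieces support \emph{keyed aggregation}: given a key and a value at each token, every token learns the aggregate of the values in its piece that have its key.
\end{enumerate}
The construction and each keyed aggregation use $(q+D)\eta^{O(1)}$ rounds and $(m+kq)\eta^{O(1)}$ messages.
\end{theorem}
\end{framed}

Each application lets a constant fraction of the partners meet, so $O(\log n)$ applications suffice.

\subsection{One clustering routine for both theorems}

Both theorems come from the same routine. It keeps a virtual graph on the tokens and decomposes it into expanders. It then looks for many short paths between different expanders, and adds them as new edges if it finds them. An entropy argument shows that this stops quickly. At that point a small moving cut separates all the expanders, which is the reason for Theorem~\ref{thm:meet}(i).

Theorem~\ref{thm:lowhop} may not lose any flow, because a long route consists of many segments and needs all of them. We therefore redirect the flow between different expanders to a set of tokens that is $\lambda$ times smaller, and recurse. Each level multiplies the remaining congestion by only $O(\log n)$. The larger cost of routing inside the expanders is paid separately at each level and does not compound.

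\section{Computing Short Paths Together with a Moving Cut}\label{sec:flow}

We use the following subroutine, proved in Appendix~\ref{app:blocking}.

\begin{lemma}[Blocking flows]\label{lem:blocking}
Consider an acyclic digraph with integer capacities in which every directed path has at most $h$ arcs. Let $S$ be a set of vertices without incoming arcs, and $T$ a disjoint set without outgoing arcs. In $\poly(h,\log n)$ rounds one can deterministically find a feasible integral $S$--$T$ flow that saturates an arc of every $S$--$T$ path.
\end{lemma}

In the next lemma the running time depends polynomially on $h$, while the loss in congestion is only logarithmic.

\begin{lemma}\label{lem:sat}
Let $H$ have positive integer capacities $c$, let $S,T$ be disjoint vertex sets, let $h\ge1$, and put $\Lambda=\lceil\log 2h\rceil$. In $\poly(h,\log n)$ $H$-rounds one can deterministically find a multiset $F$ of $S$--$T$ paths and a moving cut $\ell$ such that:
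\begin{enumerate}[(a)]
\item every path has fewer than $2h$ edges, and each edge $e$ is on at most $\Lambda c(e)$ paths;
\item $\dist_\ell(S,T)\ge2h$;
\item there are charges $z(\pi,e)\ge0$, for $\pi\in F$ and $e\in\pi$, with
\[
\sum_{e\in\pi}z(\pi,e)<2h\quad\text{for all }\pi,\qquad \sum_{\pi\ni e}z(\pi,e)\ge c(e)(\ell(e)-1)\quad\text{for all }e.
\]
In particular $\capa(\ell)\le2h|F|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $F=\emptyset$. Let $f(e)$ count the paths on $e$, and maintain $\ell(e)=2^{\lfloor f(e)/c(e)\rfloor}$. We run phases $d=1,\dots,2h-1$, with the invariant that $\dist_\ell(S,T)\ge d$ when phase $d$ starts.

In phase $d$, compute $\delta(v)=\dist_\ell(S,v)$ up to distance $d$ by Bellman--Ford. Each edge $e=uv$ with $\delta(u)+\ell(e)=\delta(v)\le d$ becomes an arc from $u$ to $v$ of capacity $c(e)-(f(e)\bmod c(e))$. This digraph is acyclic, and its $S$--$T$ paths are exactly the $S$--$T$ paths of length $d$. Compute a blocking flow and add its paths to $F$. Every saturated edge doubles in length, so the distance becomes at least $d+1$. This proves (b).

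Paths are added at length $d<2h$. An edge is used only while its length is below $2h$, and it receives at most $c(e)$ paths at each length. This proves (a). Let $z(\pi,e)$ be the length of $e$ in the phase that adds $\pi$. The charges of $\pi$ sum to $d$. An edge received exactly $c(e)$ paths at each of the lengths $1,2,4,\dots,\ell(e)/2$. This proves (c).

Only flow values are communicated. Each vertex splits the flow of a phase into paths by matching its incoming units to its outgoing units. Numbering the units on each edge gives the lanes.
\end{proof}

\section{Clustering Tokens into Expanders}\label{sec:cluster}

\begin{lemma}\label{lem:cluster}
Let $H$ have positive integer capacities $c$, let $A$ be a set of $k\ge1$ tokens of $H$, and let $h\ge1$ and $\eps\in(0,1)$. For some $\sigma=(\lambda/\eps)^{O(1)}$ independent of $h$, one can deterministically compute a multigraph $X$ on $A$, a partition of $A$ into pieces and a moving cut $\ell$ in $H$ such that:
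\begin{enumerate}[(a)]
\item every edge of $X$ is realized by a path of fewer than $2h$ edges of $H$, and each edge $e$ of $H$ is on at most $\sigma c(e)$ of these paths;
\item every piece with at least two tokens is spanned by a subgraph of $X$ of conductance at least $1/\sigma$;
\item tokens in different pieces are at $\ell$-distance at least $2h$;
\item $\capa(\ell)\le\eps hk$.
\end{enumerate}
The algorithm uses $\poly(h)\,\sigma$ $H$-rounds, $\sigma$ $X$-rounds and $\sigma$ global sums.
\end{lemma}

Token edges have capacity one, so (a) also bounds the degrees of $X$ by $\sigma$.

\begin{proof}
Let $b=O(\log n)$ be the length of token IDs, and set
\[
\Lambda=\lceil\log2h\rceil,\qquad\theta=\frac{\eps}{2b},\qquad\rho=\frac{\theta}{2\Lambda},\qquad t=1+\Big\lceil\frac{8\ln k}{\rho}\Big\rceil .
\]
Start with $X$ empty and repeat the following.
\begin{enumerate}
\item Apply Theorem~\ref{thm:cs}(a), with parameter $\rho/(8t^2\Lambda^2)$, to the simple graph underlying $X$. The pieces are the vertex sets of the resulting expanders, with all other tokens as singletons. Name each piece by flooding its smallest ID.
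\item For each bit position $i\le b$, apply Lemma~\ref{lem:sat}. The set $S$ consists of the tokens whose piece name has $i$-th bit $0$, and $T$ consists of the other tokens. Call the output $(F_i,\ell_i)$.
\item If some $|F_i|\ge\theta k$, add the paths of one such $F_i$ to $X$ as edges. Otherwise stop, and output $\ell=1+\sum_i(\ell_i-1)$.
\end{enumerate}
Suppose the algorithm stops. Two different pieces differ in some bit $i$, and $\ell\ge\ell_i$, which gives (c). Also $\capa(\ell)\le b\cdot2h\theta k=\eps hk$, which gives (d). We show that fewer than $t$ additions occur. Since $t$ and $\Lambda$ are at most $(\log n/\eps)^{O(1)}$, this gives (a), (b) and the stated cost.

\paragraph{The potential.} Each added $F_i$ has maximum degree at most $\Lambda$ on $A$. It therefore contains a matching with at least $\theta k/(2\Lambda)=\rho k$ edges. Fix one such matching for each addition.

For the analysis, give each token $u$ a probability distribution $p_u$ on $A$, initially concentrated on $u$. At each addition, replace $p_u$ and $p_v$ by their average for every edge $uv$ of the matching. Let $\Phi$ be the sum of the entropies of the $p_u$, in nats. Then $\Phi$ starts at zero and never exceeds $k\ln k$.

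\paragraph{Each addition makes progress.} Consider one of the first $t$ additions, and fix the partition computed just before it. At that time $X$ has maximum degree at most $t\Lambda$. Its underlying simple graph has at most $t\Lambda k/2$ edges, each of multiplicity at most $t\Lambda$. So at most $\rho k/8$ edges of $X$ join different pieces.

Define the \emph{leak} of $u$ as the mass of $p_u$ outside the piece of $u$. Replay all earlier averaging steps against this fixed partition. The total leak starts at zero. Averaging inside a piece does not change it, and averaging across pieces raises it by at most one. The total leak is therefore at most $\rho k/8$, and at most $\rho k/2$ tokens have leak above $1/4$.

Hence at least $\rho k/2$ edges $uv$ of the new matching have leak at most $1/4$ at both ends. Their ends lie in different pieces, so $p_u$ and $p_v$ have total variation distance at least $1/2$. Each is then at distance at least $1/4$ from their average $\bar p$. By Pinsker's inequality, averaging them raises $\Phi$ by
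\[
\mathrm{KL}(p_u\,\|\,\bar p)+\mathrm{KL}(p_v\,\|\,\bar p)\ge2\cdot2\cdot(1/4)^2=1/4 .
\]
No averaging step lowers $\Phi$. Thus the addition raises $\Phi$ by at least $\rho k/8$. After $t$ additions we would have $\Phi>k\ln k$, a contradiction.
\end{proof}

\section{Constructing Low-Hop Networks}\label{sec:lowhop}

In this section we prove Theorem~\ref{thm:lowhop}. All capacities are one.

\subsection{Redirecting flow to fewer tokens}

\begin{lemma}\label{lem:level}
Let $A$ be a nonempty set of tokens of $H$, let $h\ge1$, and put $\Lambda=\lceil\log2h\rceil$. With $\poly(h)\lambda^{O(1)}$ $H$-rounds and $\lambda^{O(1)}$ global sums one can deterministically compute a set $A'\subseteq A$ with $|A'|\le|A|/\lambda$, and a multigraph $X$ on $A$ that is $(6h,\lambda^{O(1)})$-embedded in $H$, with the following property.

For every flow $g$ between tokens of $A$ with dilation $h$ and congestion $\gamma$, there is a flow $g'$ between tokens of $A'$ with dilation $5h$ and congestion $3\Lambda\gamma$. The demand of $g$ can be served by routes that each consist of $\lambda^{O(1)}$ edges of $X$ and at most one \emph{jump} between two tokens of $A'$. The jumps together form exactly the demand of $g'$, and the congestion in $X$ is $\lambda^{O(1)}\gamma$.
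\end{lemma}
\begin{proof}
\textbf{Construction.} Apply Lemma~\ref{lem:cluster} with hop bound $3h$ and $\eps=1/(6\Lambda\lambda)$, obtaining $X$, the pieces and $\ell$. Here $\sigma=\lambda^{O(1)}$, and Lemma~\ref{lem:transfer} simulates each $X$-round by $O(h\sigma)$ $H$-rounds.

For each piece $C$, define its \emph{region} $R_C=\{v:\dist_\ell(v,C)<3h\}$. Distinct pieces are at distance at least $6h$, so the regions are disjoint and $R_C\cap A=C$. Bellman--Ford finds them in $O(h)$ rounds.

Let $H'$ be the disjoint union of the subgraphs $H[R_C]$, with the following additions. For every edge $uv$ with $u\in R_C$ and $v\notin R_C$, attach to $u$ a new leaf, called an \emph{exit}, by a copy of that edge. Each edge of $H$ has at most two copies in $H'$, and every token still has degree one.

Apply Lemma~\ref{lem:sat} to $H'$ with hop bound $h$, from $A$ to the exits. Call the output $(F,\ell')$ and the charges $z$. Let $a(\pi)$ be the token at which $\pi\in F$ starts, and let $A'=\{a(\pi):\pi\in F\}$.

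\medskip\noindent\textbf{The size of $A'$.} Viewed in $H$, each $\pi\in F$ has fewer than $2h$ edges and leads from a piece to a vertex outside its region. Its $\ell$-length is at least $3h$, so $\sum_{e\in\pi}(\ell(e)-1)>h$. Each edge of $H$ is used at most $2\Lambda$ times. Therefore
\[
h|F|\le2\Lambda\,\capa(\ell)\le6\Lambda\eps h|A|=h|A|/\lambda .
\]

\medskip\noindent\textbf{Assigning paths of $g$ to paths of $F$.} Let $p$ be a path of $g$ from $s\in C$ to $t\in C'$, where $C\ne C'$. Since $t\notin R_C$, the path leaves $R_C$. Its prefix through the first edge leaving $R_C$ is a path $p_s$ of $H'$ from $s$ to an exit. Define $p_t$ symmetrically from $t$. These two paths lie in different components of $H'$. So the total weight of all such prefixes on any edge of $H'$ is at most $\gamma$.

The path $p_s$ has at most $h$ edges and $\ell'$-length at least $2h$. Hence $\sum_{e\in p_s}(\ell'(e)-1)\ge h$. Choose an edge $e\in p_s$ with probability proportional to $\ell'(e)-1$. Then choose a path $\pi\in F$ through $e$ with probability proportional to $z(\pi,e)$. Independently choose $e'$ and $\pi'$ for $p_t$. These probabilities only describe how the weight of $p$ is split; the algorithm makes no random choices.

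By Lemma~\ref{lem:sat}(c), the total weight assigned to any fixed $\pi\in F$ is at most
\begin{equation}\label{eq:charge}
\sum_{e\in\pi:\ \ell'(e)>1}\gamma\cdot\frac{\ell'(e)-1}{h}\cdot\frac{z(\pi,e)}{\ell'(e)-1}\le2\gamma .
\end{equation}

\medskip\noindent\textbf{The flow $g'$.} Let $x$ be an endpoint of $e$ that is not an exit, and let $y$ be such an endpoint of $e'$. Put into $g'$ the walk that follows $\pi$ from $a(\pi)$ to $x$, then $p$ from $x$ to $y$, and then $\pi'$ back to $a(\pi')$. It has at most $5h$ edges and uses no exit edge of $\pi$ or $\pi'$. By~\eqref{eq:charge} and Lemma~\ref{lem:sat}(a), the congestion of $g'$ is at most $\gamma+2\Lambda\gamma\le3\Lambda\gamma$.

The path $\pi$ meets $p_s$, so it belongs to the region $R_C$, and hence $a(\pi)\in C$. Likewise $a(\pi')\in C'$. We serve this share of $p$ by going from $s$ to $a(\pi)$ inside $C$, jumping to $a(\pi')$, and going to $t$ inside $C'$. A path of $g$ with both ends in one piece is served inside that piece, with no jump.

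It remains to route the demand inside the pieces. A token is an endpoint of at most $\gamma$ units of $g$, and it starts at most $\Lambda$ paths of $F$. So it is an endpoint of at most $\gamma+2\Lambda\gamma$ units of this demand. Lemmas~\ref{lem:cluster}(b) and~\ref{lem:expflow} route it in $X$ with dilation $\lambda^{O(1)}$ and congestion $\lambda^{O(1)}\gamma$.
\end{proof}

\subsection{Shortcutting one length scale}

In the next lemma it is essential that $\kappa$ does not depend on $\beta$.

\begin{lemma}\label{lem:scale}
There is an integer $\kappa=\lambda^{O(1)}$ such that the following holds for every multigraph $H$ on $V$ with at most $n^3$ edges and every $1\le\beta\le n$. With $\poly(\beta)\lambda^{O(1)}$ $H$-rounds and $\lambda^{O(1)}$ global sums one can deterministically compute a loopless multigraph $H^+$ on $V$ that is $(\kappa\beta,\kappa)$-embedded in $H$. The demand of every flow in $H$ with dilation $\beta$ and congestion $\gamma$ can be routed in $H^+$ with dilation $\kappa$ and congestion $\kappa\gamma$.
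\end{lemma}
\begin{proof}
Let $A_0$ contain one token at $v$ for every edge incident to $v$. For $j=0,1,\dots$, apply Lemma~\ref{lem:level} to $A_j$ with $h_j=5^j(\beta+2)$, obtaining $X_j$ and $A_{j+1}$. Stop at the first $J$ with $A_J=\emptyset$. Then $J=O(\log n/\log\lambda)$, so by~\eqref{eq:param} both $5^J$ and $(O(\log n))^J$ are $\lambda^{O(1)}$.

Let $H^+$ be the union of the $X_j$, with each token identified with its host and loops deleted. The bounds on the embedding and on the cost follow from Lemma~\ref{lem:level}.

Now take a flow with dilation $\beta$ and congestion $\gamma$. Extend each path at both ends to the tokens that belong to its first and last edges. This gives a flow $g_0$ between tokens of $A_0$ with dilation $h_0$ and congestion $\gamma$. Lemma~\ref{lem:level} yields flows $g_1,\dots,g_J$, where $g_j$ runs between tokens of $A_j$ with dilation $h_j$ and congestion $(O(\log n))^j\gamma\le\lambda^{O(1)}\gamma$.

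Since $A_J$ is empty, $g_J=0$, and the routes for $g_{J-1}$ have no jumps. Working backwards, replace the jumps in the routes for $g_j$ by the routes for $g_{j+1}$. The resulting routes for $g_0$ have $J\lambda^{O(1)}$ edges. Each $X_j$ is used only at level $j$, with congestion $\lambda^{O(1)}\gamma$. Choose $\kappa$ to exceed all these bounds.
\end{proof}

\subsection{Stacking the scales}

\begin{proof}[Proof of Theorem~\ref{thm:lowhop}]
Let $\beta=\kappa\eta$ and $r=\lceil\log q/\log\eta\rceil$. Define $G_0=G$ and $G_{i+1}=G_i^+$ by Lemma~\ref{lem:scale}, and let $G^*=G_r$. We have $\eta^r\le q\eta$, and $\kappa^r=\eta^{O(1)}$ by~\eqref{eq:param}. By composition, $G_i$ is $((\kappa^2\eta)^i,\kappa^i)$-embedded in $G$. For $i\le r$ this is a $(q\eta^{O(1)},\eta^{O(1)})$-embedding. In particular $G_i$ has at most $\kappa^im\le n^3$ edges, as the lemma requires.

By Lemma~\ref{lem:transfer}, a $G_i$-round takes $q\eta^{O(1)}$ rounds and $m\eta^{O(1)}$ messages of $G$. Building $G_{i+1}$ takes $\poly(\beta)\lambda^{O(1)}=\eta^{O(1)}$ such rounds and $\lambda^{O(1)}$ global sums. This gives the stated cost.

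Suppose a demand is routed in $G_i$ with dilation $L_i$ and congestion $\gamma_i$. Cut each path into at most $\lceil L_i/\beta\rceil$ segments of at most $\beta$ edges. The segments form a flow of congestion $\gamma_i$. Reroute it in $G_{i+1}$ and concatenate the new segments. We get
\[
L_{i+1}\le\kappa\lceil L_i/\beta\rceil\le L_i/\eta+\kappa,\qquad\gamma_{i+1}\le\kappa\gamma_i .
\]
Starting from $L_0=q$ and $\gamma_0=\gamma$, we reach $L_r\le q/\eta^r+2\kappa\le3\kappa$ and $\gamma_r\le\kappa^r\gamma$.
\end{proof}

\section{Matching the Lower Bounds in Time and Messages}\label{sec:match}

\subsection{The meeting theorem}

\begin{proof}[Proof of Theorem~\ref{thm:meet}]
Construct $G^*$ for the given $q$, with $\kappa$ and $r$ as above. Give each of its edges capacity $q\kappa^r$, attach the tokens, and call the result $H$. Apply Lemma~\ref{lem:cluster} with $h=3\kappa+2$ and $\eps=1/10$. Both $h$ and $\sigma$ are $\lambda^{O(1)}$.

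\paragraph{Few pairs are split.} Take disjoint pairs as in (i). By the proof of Theorem~\ref{thm:lowhop}, one unit for each pair can be routed in $H$ with dilation $h$ and weight at most $c(e)$ on every edge $e$. Every path that serves a split pair has $\ell$-length at least $2h$, so the sum of $\ell(e)-1$ over its edges is at least $h$. If $s$ pairs are split, then $sh\le\capa(\ell)\le hk/10$.

\paragraph{The cost of a virtual round.} An $H$-round takes $q\eta^{O(1)}$ rounds and $m\eta^{O(1)}$ messages. To simulate an $X$-round, advance all its messages by one edge of $H$ at a time. This takes at most $2h$ transfers over $G^*$. Each transfer has at most $\sigma k$ messages in total, and at most $\sigma q\kappa^r$ per edge and direction. By Lemma~\ref{lem:transfer}, an $X$-round therefore takes $q\eta^{O(1)}$ rounds and $kq\eta^{O(1)}$ messages. This bounds the cost of the construction.

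\paragraph{Keyed aggregation.} In each piece $C$ with at least two tokens, work on the expander of Lemma~\ref{lem:cluster}(b). Its diameter is $\lambda^{O(1)}$. Use a BFS tree and its subtree sizes to number the tokens $1,\dots,|C|$, and take these numbers as addresses in Theorem~\ref{thm:cs}(b). A step in which every position sends and receives $O(1)$ records then takes $\eta^{O(1)}$ $X$-rounds.

Sort the records (key, value, origin) by key with Batcher's network~\cite{Bat68}, in $O(\log^2n)$ steps. Records with equal keys now form a consecutive run. Another $O(\log n)$ doubling steps compute the aggregate of each run at its last position and spread it over the run. One more step returns the results to the origins.
\end{proof}

\subsection{Communication for pairs}

\begin{proof}[Proof of Theorem~\ref{thm:instance}(a)]
Try $q=1,2,4,\dots$, running $O(\log n)$ iterations for each value. In an iteration, place a token at both ends of every unfinished pair and apply Theorem~\ref{thm:meet}. Then perform a keyed aggregation with the pair labels as keys. If both tokens of a pair are in one piece, they learn this and exchange their messages.

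Suppose $q\ge Q(S)$ and $k'$ pairs are unfinished. At most $2k'/10$ of them are split, so $O(\log n)$ iterations finish all pairs. A global sum detects this. We therefore stop with $q<2Q(S)$, which gives the stated cost.
\end{proof}

\subsection{Lifting pairs to parts}

We use a deterministic form of Bor\r{u}vka merging. Suppose the nodes are partitioned into connected \emph{clusters}, each labeled by the $b$-bit ID of one of its nodes. Suppose also that each \emph{active} cluster has chosen an edge to another cluster, its \emph{target}.

\begin{lemma}\label{lem:merge}
With $O(1)$ aggregations inside the clusters and $2b$ global sums, one can select at least a $1/(2b)$ fraction of the active clusters so that no target of a selected cluster is selected.
\end{lemma}
\begin{proof}
For a position $i$ and a bit $x$, consider the active clusters whose label has $i$-th bit $x$ and whose target's label does not. Each of these $2b$ families has the required property, and every active cluster belongs to at least one. Select the largest family.
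\end{proof}

In a \emph{merging phase}, neighbors exchange labels, active clusters choose their edges, and each selected cluster joins its target and adopts its label. If inactive clusters stay inactive when others join them, then no active cluster remains after $O(\log^2n)$ phases.

\begin{proof}[Proof of Theorem~\ref{thm:instance}(b)]
Treat nodes outside all parts as singleton parts. We describe an attempt with parameter $q$. It costs $(q+D)\eta^{O(1)}$ rounds and $m\eta^{O(1)}$ messages, and it succeeds if $q\ge2Q(\calP)$. We then double $q$ until a global sum reports success.

\paragraph{Fragments.} Start with singleton clusters. A cluster is active if it has fewer than $q$ nodes and is not a whole part. An active cluster chooses an outgoing edge inside its part.

Each cluster keeps a rooted spanning tree, which it uses for aggregation. A joining cluster reroots its tree at its chosen edge and hangs it below the target. This adds at most $q$ to the depth in each phase, so all trees have depth $O(q\log^2n)$. The merging takes $\tilde O(q+D)$ rounds and $\tilde O(m)$ messages.

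Call the final clusters \emph{fragments}. A fragment that is not a whole part has at least $q$ nodes, so there are at most $n/q$ such fragments.

\paragraph{Groups.} We now merge the fragments of each part into \emph{groups}, which need not be connected. Initially each fragment is a group, led by its root. A group is \emph{complete} if it is a whole part.

Repeat the following $O(\log n)$ times. Place a token at the leader of every incomplete group and apply Theorem~\ref{thm:meet}. Merge all groups whose tokens have the same part label and lie in the same piece. A keyed aggregation makes the smallest of their leaders the new leader. There are at most $n/q$ tokens, so each use of Theorem~\ref{thm:meet} costs $m\eta^{O(1)}$ messages.

We can aggregate inside the current groups at any time. First convergecast in the fragments. Next pass the values to the successive leaders, with one keyed aggregation for each earlier iteration. Finally distribute the results through the same iterations in reverse order, and broadcast in the fragments. In particular, a group can test whether it is complete. It broadcasts its leader's ID and checks whether any edge of its part leaves it. Once all groups are complete, this procedure solves part-wise aggregation.

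\paragraph{Progress.} Suppose $q\ge2Q(\calP)$, and consider an iteration with $k$ tokens. Fix an optimal shortcut $(H_i)$. The graph $G[P_i]\cup H_i$ contains a tree of depth at most $Q(\calP)$ that includes all nodes of $P_i$.

Pair up all but at most one of the tokens of $P_i$ so that the total length of the tree paths is minimum. These paths are edge-disjoint, since two paths with a common edge could be re-paired more cheaply. Over all parts, the paths have dilation at most $2Q(\calP)\le q$ and congestion at most $Q(\calP)+1\le q$.

A part with a token has at least two tokens, so there are at least $k/3$ pairs. At most $k/10$ of them are split. The pairs are disjoint, so the merging removes at least one token for each unsplit pair. Hence at most $4k/5$ tokens remain, and $O(\log n)$ iterations complete all groups.

\paragraph{The shortcut.} Run one more aggregation to compute the minimum ID in each part. Tag every packet that carries a value with the label of its part. Assign to each part the edges crossed by packets with its tag. If the aggregation takes $T$ rounds, each edge is assigned to at most $2T$ parts. The minimum ID reaches each node of its part along at most $T$ assigned edges. So the shortcut has quality at most $4T$.
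\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The clusters of a merging phase are labeled parts. Since $D\le\SQ(G)$, Theorem~\ref{thm:instance}(b) implements a phase with $\SQ(G)\eta^{O(1)}$ rounds and $m\eta^{O(1)}$ messages.

For parts given by marked edges, start from singletons and let a cluster be active while a marked edge leaves it. After $O(\log^2n)$ phases the clusters are the components, and they are labeled. One more application of Theorem~\ref{thm:instance}(b) performs the aggregation. Counting the components by a global sum verifies connectivity.

For MST, let every cluster other than $V$ be active and choose its lightest outgoing edge, breaking ties by IDs. By the cut property, the edges along which clusters merge form the MST. A global sum gives its weight. Appendix~\ref{app:async} treats asynchronous networks.
\end{proof}

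\begin{proof}[Proof of Corollary~\ref{cor:minor}]
A Minor-Aggregation round consists of $O(1)$ aggregations over the components of a set of marked edges and one exchange between neighbors, all on $\tilde O(1)$-bit values. Theorem~\ref{thm:main} simulates it, with a polylogarithmic factor for the longer values. Exact weighted min-cut has a randomized algorithm with $\tilde O(1)$ such rounds~\cite{GZ22}. Undirected $(1+\eps)$-approximate shortest paths have one with $\poly(1/\eps)\,n^{o(1)}$ such rounds~\cite{ZGYHS22}.
\end{proof}

\section{Conclusions and Open Questions}\label{sec:conclusion}

Up to subpolynomial factors, one deterministic algorithm computes an MST as fast as each network allows and with as few messages as the worst case allows. Three questions remain.

\paragraph{Polylogarithmic overhead.} Can $\eta^{O(1)}$ be replaced by $\poly\log n$? This is open even for randomized algorithms on constant-degree expanders, where the best published bound is $2^{O(\sqrt{\log n})}$ rounds~\cite{GL18}.

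\paragraph{Determinism for more problems.} Our simulation is deterministic, but the min-cut and shortest path algorithms used in Corollary~\ref{cor:minor} are not. It would be natural to derandomize them within the same bounds.

\paragraph{Memory.} A node at a bottleneck may have to buffer about $\SQ(G)$ messages in our algorithm. Can the small memory of~\cite{EG26} be combined with universally-optimal time?

\appendix
\section{Deferred Proof of Section~\ref{sec:flow}: Blocking Flows}\label{app:blocking}

\begin{proof}[Proof of Lemma~\ref{lem:blocking}]
Write $u$ for the capacities, $\mathrm{OPT}$ for the maximum flow value, and $|f|$ for the value of a flow $f$. It suffices to find an integral flow of value at least $\mathrm{OPT}/(4h)$. Subtracting a flow from the capacities lowers $\mathrm{OPT}$ by at least its value. So $O(h\log n)$ repetitions bring $\mathrm{OPT}$ to zero, and the sum of the flows is blocking. In each repetition we ignore arcs of capacity zero.

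\paragraph{A flow for scaled capacities.} Choose $B=O(h\log n)$, $B\ge1$, such that there are at most $2^B$ paths from $S$ to $T$. Use the capacities $2^Bu$, and start with one unit on every $S$--$T$ path. Call an arc \emph{tight} if it carries more than half of its capacity. Repeatedly double the flow on every path that has no tight arc. The flow stays feasible, and after $B+O(\log n)$ iterations every path has a tight arc.

All paths doubled in one iteration carry the same amount. An arc therefore needs only the number of these paths through it. This is the number of paths from $S$ to its tail times the number from its head to $T$, both avoiding tight arcs. These counts have $O(h\log n)$ bits and are computed in $\poly(h,\log n)$ rounds.

The tight arcs separate $S$ from $T$, so the final flow $f$ satisfies
\[
2^B\,\mathrm{OPT}\le\sum_{e\text{ tight}}2^Bu(e)\le2\sum_ef(e)\le2h|f| .
\]

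\paragraph{Halving a flow.} Let $L=8hB$. From any integral flow $f$ we compute an integral flow $g$ with
\begin{equation}\label{eq:half}
g(e)\le\lceil f(e)/2\rceil\quad\text{for all }e,\qquad|g|\ge\Big(\frac12-\frac{2h}{L}\Big)|f| .
\end{equation}
Call a vertex \emph{internal} if it is outside $S\cup T$. An internal vertex has an even number of incident arcs with odd flow, and it pairs them arbitrarily. The odd arcs then form edge-disjoint undirected trails. There are at most $h|f|$ odd arcs.

On each trail with more than $L$ arcs, select arcs that are at least $L$ apart, such that every arc is within $O(L\log n)$ of a selected one. The ruling set algorithm of~\cite{AGLP89} does this in $O(L\log n)$ rounds. Cut the trail at one end of each selected arc. There are at most $2h|f|/L$ cuts, and every remaining trail has $O(L\log n)$ arcs.

Choose a direction for each remaining trail. Round $f(e)/2$ up on arcs traversed forwards and down on arcs traversed backwards. Reversing a trail swaps the two cases, so choose the direction that rounds up at least half of its arcs leaving $S$. Even arcs get $f(e)/2$. At least $|f|/2$ now leaves $S$. An uncut pairing preserves conservation, and a cut creates an imbalance of at most one.

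To restore conservation, first sweep forwards, letting each internal vertex reduce its outflow to at most its inflow. The amount absorbed at a vertex is at most its surplus before the sweep. So at least $|f|/2-2h|f|/L$ reaches $T$. Then sweep backwards, letting each internal vertex reduce its inflow to its outflow. This leaves the arcs into $T$ unchanged. Each sweep takes $h$ steps, and the result satisfies~\eqref{eq:half}.

Apply this halving $B$ times to the scaled flow. The result is feasible for $u$, and its value is at least $2^{-B}(1-\frac1{2B})^B|f|\ge\mathrm{OPT}/(4h)$.
\end{proof}

\section{Deferred Proof of Section~\ref{sec:match}: Asynchronous Networks}\label{app:async}

In the asynchronous model, an adversary delays each message by at most one time unit. A node sends its next message over an edge once the previous one has been acknowledged. Ghaffari and Trygub~\cite{GT23} give deterministic algorithms in this model for leader election and BFS, with $\tilde O(D)$ time and $\tilde O(m)$ messages. We use them to build the global tree.

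The rest of our algorithm is a sequence of $\eta^{O(1)}$ \emph{stages}. Each stage is either a transfer as in Lemma~\ref{lem:transfer}, or a broadcast, convergecast or rerooting on node-disjoint trees. Virtual graphs are embedded in $G$ by composition, and an exchange between neighbors is a transfer with $d=c=1$. The clock is used only to move from one stage to the next.

The operations on trees are driven by message arrivals, and they detect their own completion by an echo. In a transfer, every message carries its lane number, and each edge serves its nonempty lanes in cyclic order. A message at the head of its lane crosses within $O(c)$ time. By induction, the $j$-th message on a walk crosses the $i$-th edge by time $O(c(i+j))$. The receiver returns an acknowledgment along the same walk. The bounds of Lemma~\ref{lem:transfer} thus hold up to a constant factor, and each sender learns when its messages have arrived.

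After each stage, a convergecast on the global tree confirms that all nodes have finished. The root then announces the next stage. Messages carry their stage number and are buffered if they arrive early. These barriers add $D\eta^{O(1)}$ time and $n\eta^{O(1)}$ messages in total, which is within the bounds of Theorem~\ref{thm:main}.

\end{document}
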